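\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Compact quotients and boundary regularity]
{Compact Quotients of Bounded Domains and the Regularity of the Boundary}
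\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\C^n$ be a bounded domain that covers a compact complex
manifold. We prove that $\Omega$ is a bounded symmetric domain if its
boundary is locally the graph of a continuous function, or if $\Omega$ is
star-shaped. This removes convexity from Frankel's theorem. If the boundary
is $C^1$, then $\Omega$ is biholomorphic to the ball. That conclusion was
known for $C^2$ boundaries by Wong and Rosay and for $C^{1,1}$ boundaries by
Zimmer, and it is false for Lipschitz boundaries. We also show that the
Teichm\"uller space of genus $g\ge2$ is not biholomorphic to a bounded
domain with $C^1$ boundary. Rescaled Euclidean translations produce a
holomorphic vector field whose K\"ahler--Einstein divergence is a Laplace
eigenfunction with nonpositive real part. The main step is a uniqueness
theorem for such fields.
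\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Wong~\cite{Wong} and Rosay~\cite{Rosay}, a bounded domain
with $C^2$ boundary that is homogeneous, or that covers a compact complex
manifold, is biholomorphic to the unit ball. Without a hypothesis on the
boundary there are many more domains with compact quotients. They include
all bounded symmetric domains, and also nonsymmetric ones such as the
universal covers of Kodaira fibrations. Symmetry has been deduced from
several assumptions on the shape of the domain. Vey~\cite{Vey} treated
generalized Siegel domains and Frankel~\cite{Frankel89} treated convex
domains. A recent preprint~\cite{OpenAI} treats semialgebraic domains,
answering a question of Koll\'ar--Pardon~\cite{KP}.
Pinchuk~\cite{Pinchuk} showed that a bounded homogeneous domain with
piecewise $C^2$ boundary is a product of balls.

The Wong--Rosay argument starts from a strongly pseudoconvex boundary point,
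so it needs two derivatives. One is led to ask how much regularity the
conclusion itself requires.

\begin{problem}\label{prob}
Let $\Omega\subset\C^n$ be a bounded domain that covers a compact complex
manifold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\partial\Omega$ is $C^1$, is $\Omega$ biholomorphic to the ball?
\item If $\partial\Omega$ is Lipschitz, is $\Omega$ symmetric?
\end{enumerate}
\end{problem}

Zimmer proved the conclusion of (a) for $C^{1,1}$
boundaries~\cite{ZimmerCompact}, and for convex domains with $C^{1,\alpha}$
boundary even when the quotient only has finite volume~\cite{ZimmerFinite}.
Frankel's theorem is the convex case of (b). To our knowledge, both
questions have remained open in general.

We answer both affirmatively. In (b), continuity of the boundary is enough.
In both parts, the regularity is needed only near one suitable point.

Our terminology is as follows. A domain $\Omega$ \emph{covers} a manifold
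$M$ if $M=\Omega/\Gamma$ for a group $\Gamma\subset\Aut(\Omega)$ acting
freely and properly discontinuously. The boundary is \emph{continuous near}
$p\in\partial\Omega$ if, in some real affine coordinates and some
neighborhood $U$ of $p$,
\begin{equation}\label{eq:graph}
 \Omega\cap U=\{x\in U:x_{2n}>\chi(x_1,\ldots,x_{2n-1})\}
\end{equation}
with $\chi$ continuous. It is Lipschitz or $C^1$ near $p$ if $\chi$ can be
chosen so. We call $p$ a \emph{peak point} if some
$\psi\in C(\overline\Omega)$, holomorphic in $\Omega$, satisfies $\psi(p)=1$
and $|\psi|<1$ on $\overline\Omega\setminus\{p\}$. Every bounded domain has
a peak point: take $p\in\overline\Omega$ of maximal norm and
$\psi(z)=\exp(\ip zp-|p|^2)$. A complex manifold is \emph{holomorphically
contractible} if its identity map is homotopic to a constant through
holomorphic self-maps.

The first theorem contains the answer to Problem~\ref{prob}(b).

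\begin{maintheorem}\label{thm:A}
Let $\Omega\subset\C^n$ be a bounded domain that covers a compact complex
manifold. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Omega$ is a bounded symmetric domain;
\item $\Omega$ is biholomorphic to a bounded domain with continuous
boundary;
\item $\Omega$ is biholomorphic to a bounded domain whose boundary is
continuous near one peak point;
\item $\Omega$ is biholomorphic to a star-shaped domain;
\item $\Omega$ is holomorphically contractible.
\end{enumerate}
\end{maintheorem}

Every bounded symmetric domain has a bounded convex realization, so nothing
more can be said under a Lipschitz hypothesis. One continuous derivative
leaves only the ball.

\begin{maintheorem}\label{thm:B}
Let $\Omega\subset\C^n$ be a bounded domain that either covers a compact
complex manifold or is homogeneous. If $\partial\Omega$ is $C^1$, or merely
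$C^1$ near one peak point, then $\Omega$ is biholomorphic to the unit ball.
\end{maintheorem}

Part of the proof also applies to quasi-projective quotients, with the
following consequence.

\begin{maintheorem}\label{thm:C}
For $g\ge2$, the Teichm\"uller space $\mathcal T_g$ is not biholomorphic to
a bounded domain whose boundary is $C^1$ near a peak point. In particular,
it has no bounded realization with $C^1$ boundary.
\end{maintheorem}

Convex realizations of $\mathcal T_g$ were excluded by
Markovic~\cite{Markovic}, and realizations with a locally strictly convex
boundary point by Gupta--Seshadri~\cite{GS}. For $C^2$ boundaries see
also~\cite{ZimmerFinite}.

Our approach resembles the scheme by which Ma--Zhang~\cite{MZ} characterized
compact Toeplitz operators. They rescale at the boundary and pass to a limit
object, called a profile, on a model space. A comparison of Euclidean and
invariant volume leads from the profile to Laplace eigenfunctions obeying a
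one-ended bound, and a uniqueness theorem makes these vanish. Their model is
complex hyperbolic space and their profiles are limits of symbols. Here the
model is $\Omega$ itself or a factor of it, and the profiles come from
Euclidean translations. A translation preserves Euclidean volume, while a
holomorphic self-map cannot increase K\"ahler--Einstein volume. This gives a
holomorphic vector field $Y\ne0$ with
\[
 \Delta(\Div Y)=\Div Y,\qquad \re\Div Y\le0 .
\]

Since our model is not known in advance, the uniqueness theorem of~\cite{MZ}
is not available, and Theorem~\ref{thm:unique} plays an analogous role. It says that
such a field vanishes if the automorphism group is discrete and cocompact.
The reason is that the cone of these fields would otherwise be stable under
$Y\mapsto e^{i\theta}Y$ for small $\theta$, and hence for $\theta=\pi$.
Theorem~\ref{thm:A} then follows from the splitting theorem of
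Nadel~\cite{Nadel} and Frankel~\cite{Frankel95}. For Theorem~\ref{thm:B} we
show that, at a $C^1$ boundary, the inverse Jacobian matrix of a
biholomorphism from a Siegel domain is asymptotically of rank one. The
theorems of Plessner and Luzin--Privalov then force the cone of the Siegel
domain to be a half-line.

Several ingredients have earlier sources. Producing a one-parameter group
by rescaling goes back to Frankel~\cite{Frankel89}; see also Kim~\cite{Kim}.
Zimmer~\cite{ZimmerCompact} combined rescaling with the splitting theorem.
Those arguments take limits of affine images of the domain, whereas we take
limits only of maps into a fixed manifold. The eigenvalue equation for the
divergence is classical and underlies Matsushima's
theorem~\cite{Matsushima}. Choi--Lee~\cite{CL} obtained complete vector
fields from the K\"ahler--Einstein metric in another way, using potentials
whose gradient has constant length.

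\subsection*{Organization}

The uniqueness theorem is proved in Section~\ref{sec:unique}.
Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C} are proved in
Sections~\ref{sec:C0}, \ref{sec:C1} and~\ref{sec:teich}, respectively.
Section~\ref{sec:examples} tests the hypotheses against examples.

\section{A uniqueness theorem on K\"ahler--Einstein models}
\label{sec:unique}

Let $N$ be a connected complex manifold of dimension $m\ge1$ with a complete
K\"ahler metric $\omega=i\sum g_{j\bar k}\,dz^j\wedge d\bar z^k$ satisfying
the Einstein equation
\begin{equation}\label{eq:KE}
 \partial_j\partial_{\bar k}\log\det g=g_{j\bar k}.
\end{equation}
Repeated indices are summed. The real operator
$\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ is a positive multiple of
the Laplace--Beltrami operator. The Schwarz lemma for volume
forms~\cite{YauSchwarz,MY} states that
\begin{equation}\label{eq:schwarz}
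 \varphi^*\omega^m\le\omega^m\qquad\bigl(\varphi\in\Hol(N,N)\bigr).
\end{equation}
In particular, automorphisms preserve $\omega^m$.

For a holomorphic vector field $Y=Y^j\partial_j$, let $\Phi_s$ be the local
flow of $\dot z=Y(z)$ in real time. We call $Y$ \emph{complete} if $\Phi_s$
is defined on $N$ for all $s\in\R$, and \emph{semicomplete} if it is defined
on $N$ for all $s\ge0$. The divergence with respect to $\omega^m$ is the
function
\[
 \Div Y=\partial_jY^j+Y^j\partial_j\log\det g .
\]
It is complex linear in $Y$, and
\begin{equation}\label{eq:flow-volume}
 \frac d{ds}\Phi_s^*\omega^m=\Phi_s^*\bigl(2\re(\Div Y)\,\omega^m\bigr),
 \qquad
 \Div(\gamma_*Y)\circ\gamma=\Div Y
\end{equation}
for $\gamma\in\Aut(N)$. Spaces of maps and of vector fields carry the
topology of locally uniform convergence.

\begin{theorem}[Uniqueness under a sign condition]\label{thm:unique}
Suppose that $\Aut(N)$ is discrete and that $N=\Aut(N)\cdot K$ for some
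compact set $K$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $Y$ is a holomorphic vector field on $N$ with $\re\Div Y\le0$, then
$Y=0$.
\item The identity is an isolated point of $\Hol(N,N)$.
\end{enumerate}
\end{theorem}

No growth condition is imposed on $Y$. We prepare the proof with two lemmas.

\subsection{The divergence as an eigenfunction}

\begin{lemma}\label{lem:div}
Let $Y$ be a holomorphic vector field on $N$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Delta(\Div Y)=\Div Y$, and $\Div Y\equiv0$ only if $Y=0$.
\item If $Y$ is semicomplete, then $\re\Div Y\le0$.
\item If $\re\Div Y\equiv0$, then $Y$ is complete.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:KE}, $\partial_{\bar k}\Div Y=g_{j\bar k}Y^j$, so $\Div Y$
determines $Y$. The K\"ahler identity
$\partial_lg_{j\bar k}=\partial_jg_{l\bar k}$ gives
\[
 \Delta(\Div Y)=g^{l\bar k}\partial_l(g_{j\bar k}Y^j)
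 =\partial_jY^j+Y^jg^{l\bar k}\partial_jg_{l\bar k}=\Div Y .
\]
For (ii), apply \eqref{eq:schwarz} to $\Phi_s$ and differentiate at $s=0$.
In (iii), the local flow is holomorphic and preserves $\omega^m$. By
\eqref{eq:KE} it preserves $\omega$. Thus $Y+\overline Y$ is a Killing
field, and Killing fields of complete Riemannian manifolds are complete.
\end{proof}

\subsection{Maps that do not increase volume}

Fix $o\in N$ and a holomorphic chart around $o$. Let $B_R$ be the geodesic
ball of radius $R$ about $o$; it is connected and relatively compact. For a
holomorphic map $\varphi$ close to the identity and a holomorphic vector
field $Y$, put, in the fixed chart,
\[
 \epsilon(\varphi)=|\varphi(o)-o|+\|\varphi'(o)-I\|,\qquad
 \|Y\|_o=|Y(o)|+\|Y'(o)\| .
\]
The next lemma shows that the volume inequality lets the $1$-jet at $o$
control the map on large balls.

\begin{lemma}\label{lem:propagate}
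For every $R>0$ there are $C_R,\eta_R>0$ with the following property. If
$\varphi:B_{R+4}\to N$ is holomorphic and satisfies
$\dist(\varphi(x),x)\le\eta_R$ and $\varphi^*\omega^m\le\omega^m$ on
$B_{R+4}$, then
\begin{equation}\label{eq:propagate}
 \sup_{x\in B_R}\dist(\varphi(x),x)\le C_R\,\epsilon(\varphi).
\end{equation}
\end{lemma}

\begin{proof}
Constants below depend on $R$ but not on $\varphi$. If $\eta_R$ is small,
Cauchy estimates in finitely many charts make $\varphi$ as close as we wish
to the inclusion in $C^4(B_{R+3})$. On this ball $\tilde g=\varphi^*g$ is
then a K\"ahler metric, $C^3$-close to $g$, and it also satisfies
\eqref{eq:KE}. The function
\[
 h=\log\det g-\log\det\tilde g
\]
is globally defined there and nonnegative. Subtracting the two Einstein
equations gives
\begin{equation}\label{eq:metric-difference}
 g_{j\bar k}-\tilde g_{j\bar k}=\partial_j\partial_{\bar k}h .
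\end{equation}
Put $g_s=(1-s)\tilde g+sg$ and integrate $\frac d{ds}\log\det g_s$ over
$[0,1]$. We obtain the linear equation
\[
 a^{j\bar k}\partial_j\partial_{\bar k}h=h,\qquad
 a^{j\bar k}=\int_0^1g_s^{j\bar k}\,ds .
\]
Its coefficients are uniformly elliptic and bounded in $C^2$. Since $h\ge0$,
Harnack's inequality gives $h\le Ch(o)$ on $B_{R+2}$. Interior Schauder
estimates then give $\|h\|_{C^3(B_{R+1})}\le Ch(o)$; see~\cite{GT} for both.
Moreover, $h(o)$ is a smooth function of the $1$-jet of $\varphi$ at $o$ and
vanishes at the jet of the identity. Hence $h(o)\le C\epsilon(\varphi)$. By
\eqref{eq:metric-difference}, the Levi-Civita connections of $g$ and
$\tilde g$ differ by at most $C\epsilon(\varphi)$ on $B_{R+1}$.

Let $c:[0,R]\to N$ be a unit-speed $g$-geodesic starting at $o$. Its
$\tilde g$-acceleration has length at most $C\epsilon(\varphi)$. Since
$\varphi$ is a local isometry from $\tilde g$ to $g$, the same bound holds
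for the $g$-acceleration of $\varphi\circ c$. Thus $\varphi\circ c$ solves
the geodesic equation up to an error $C\epsilon(\varphi)$, and its initial
position and velocity are within $C\epsilon(\varphi)$ of those of $c$. The
velocity vectors of both curves stay in a fixed compact subset of $TN$.
Gronwall's inequality yields
$\dist(\varphi(c(s)),c(s))\le C\epsilon(\varphi)$ for $0\le s\le R$. By
completeness, every point of $B_R$ lies on such a geodesic.
\end{proof}

\subsection{Rotation of the cone}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
(i) Let $\mathcal C$ be the set of holomorphic vector fields on $N$ with
\[
 u_Y:=-\re\Div Y\ge0 .
\]
It is a closed cone, invariant under $\Aut(N)$. Suppose
$\mathcal C\ne\{0\}$.

Let $Y\in\mathcal C$ and $R>0$. For small $s>0$ the flow $\Phi_s$ is defined
on $B_{R+4}$, and by \eqref{eq:flow-volume} it satisfies the hypotheses of
Lemma~\ref{lem:propagate}. Divide \eqref{eq:propagate} by $s$ and let
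$s\downarrow0$. This gives
\[
 \sup_{B_R}|Y+\overline Y|_g\le C_R\|Y\|_o .
\]
Consequently every nonzero element of $\mathcal C$ is a positive multiple of
an element of
\[
 \mathcal C_1=\{Y\in\mathcal C:\|Y\|_o=1\},
\]
and $\mathcal C_1$ is compact by Montel's theorem.

Let $Y\in\mathcal C\setminus\{0\}$. If $u_Y\equiv0$, then
Lemma~\ref{lem:div}(iii) gives a nontrivial one-parameter subgroup of
$\Aut(N)$, contrary to discreteness. Since $\Delta u_Y=u_Y$ and $u_Y\ge0$,
the strong maximum principle shows that
\begin{equation}\label{eq:positive}
 u_Y>0\text{ on }N\qquad(Y\in\mathcal C\setminus\{0\}).
\end{equation}
The function $(Y,x)\mapsto|\im\Div Y(x)|/u_Y(x)$ is therefore continuous on
the compact set $\mathcal C_1\times K$. Let $A>0$ be an upper bound. By
homogeneity, the bound holds on $(\mathcal C\setminus\{0\})\times K$. Given
$x\in N$, choose $\gamma\in\Aut(N)$ with $\gamma(x)\in K$ and apply the
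bound to $\gamma_*Y$. By \eqref{eq:flow-volume},
\[
 |\im\Div Y|\le Au_Y\quad\text{on all of }N\qquad(Y\in\mathcal C).
\]
Choose an integer $l\ge3$ such that $\theta=\pi/l$ satisfies
$A\sin\theta\le\cos\theta$. For every $Y\in\mathcal C$,
\[
 u_{e^{i\theta}Y}=u_Y\cos\theta+(\im\Div Y)\sin\theta\ge0 .
\]
Thus $e^{i\theta}\mathcal C\subset\mathcal C$. Applying this inclusion $l$
times gives $-\mathcal C\subset\mathcal C$, which contradicts
\eqref{eq:positive}.

(ii) Suppose that $\varphi_j\to\id$ in $\Hol(N,N)$ and $\varphi_j\ne\id$.
By \eqref{eq:schwarz}, for each $R$ the estimate \eqref{eq:propagate} holds
for $\varphi_j$ when $j$ is large. In particular
$\epsilon_j=\epsilon(\varphi_j)$ is positive for large $j$, by the identity
theorem. Also $\epsilon_j\to0$.

In every holomorphic chart, the maps $(\varphi_j-\id)/\epsilon_j$ are
eventually defined and uniformly bounded on each compact set. Pass to a
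subsequence converging in every chart of a countable atlas. Under a change
of chart these maps transform as vector fields, up to an error
$O(\epsilon_j)$. Their limits therefore form a holomorphic vector field $Y$
on $N$, and $\|Y\|_o=1$. Finally,
\[
 2\re\Div Y=\lim_{j\to\infty}\frac1{\epsilon_j}
 \log\frac{\varphi_j^*\omega^m}{\omega^m}\le0 .
\]
This contradicts (i).
\end{proof}

\section{Domains with continuous boundary}\label{sec:C0}

Call a connected complex manifold $X$ \emph{holomorphically contractible on
compact sets} if, for every open $W\Subset X$, the inclusion $W\to X$ is
homotopic to a constant through holomorphic maps $W\to X$. This property is
invariant under biholomorphisms, and it implies that all homotopy groups of
$X$ vanish. We deduce Theorem~\ref{thm:A} from an intrinsic statement.

\begin{theorem}\label{thm:intrinsic}
Let $M$ be a compact Kobayashi hyperbolic manifold with ample canonical
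bundle. If its universal cover is holomorphically contractible on compact
sets, then that cover is biholomorphic to a bounded symmetric domain.
\end{theorem}

\subsection{Elimination of the rigid factor}

We use the following result of Nadel~\cite{Nadel} and
Frankel~\cite{Frankel95}. We need only the aspherical case, for which
Farb--Weinberger~\cite{FW} gave another proof.

\begin{theorem}[Nadel, Frankel]\label{thm:split}
Let $M$ be a compact aspherical complex manifold with ample canonical
bundle. Then a finite cover of $M$ is biholomorphic to a product
$M_1\times M_2$, where the universal cover of $M_1$ is a bounded symmetric
domain and the universal cover of $M_2$ has discrete automorphism group.
Either factor may be a point.
\end{theorem}

Recall also that a covering space of a compact hyperbolic manifold is
complete hyperbolic, hence taut~\cite{Kobayashi}. Tautness is used as
follows. Suppose that holomorphic maps into a taut manifold are defined on
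the members of an exhaustion of a connected manifold, and send one point
into a fixed compact set. Then a subsequence converges locally uniformly to
a holomorphic map into the same target.

\begin{proof}[Proof of Theorem~\ref{thm:intrinsic}]
The manifold $M$ is aspherical. By Theorem~\ref{thm:split}, its universal
cover is $D\times N$, where $D$ is a bounded symmetric domain, $N$ is the
universal cover of $M_2$, and $\Aut(N)$ is discrete. Suppose $\dim N\ge1$.

As a factor of a finite cover of $M$, the manifold $M_2$ is hyperbolic and
has ample canonical bundle. By the Aubin--Yau theorem~\cite{Aubin,YauKE} it
has a metric satisfying \eqref{eq:KE}. Hence $N$ is taut and satisfies the
hypotheses of Theorem~\ref{thm:unique}. It is also holomorphically
contractible on compact sets: restrict a homotopy in $D\times N$ to a slice
$\{x\}\times W$ and project to $N$.

Fix a closed coordinate ball $B\subset N$, and write
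\[
 d_B(\varphi)=\max_{x\in B}\dist(\varphi(x),x).
\]
Let $0<\eta<\frac12\operatorname{diam}B$, and exhaust $N$ by domains
$W_j\Subset N$ containing $B$. Along a homotopy from the inclusion of $W_j$
to a constant, $d_B$ varies continuously from $0$ to at least
$\frac12\operatorname{diam}B$. So there is a holomorphic map
$\varphi_j:W_j\to N$ with $d_B(\varphi_j)=\eta$. By tautness, a subsequence
converges to a map $\varphi^\eta\in\Hol(N,N)$ with $d_B(\varphi^\eta)=\eta$.

Now let $\eta\downarrow0$. By tautness again, a sequence of the maps
$\varphi^\eta$ converges in $\Hol(N,N)$. The limit fixes $B$ pointwise, so
it is the identity. Since $\varphi^\eta\ne\id$, this contradicts
Theorem~\ref{thm:unique}(ii). Therefore $N$ is a point.
\end{proof}

\subsection{Scaling at a peak point}

\begin{lemma}\label{lem:peak}
Let $p$ be a peak point of a bounded domain $\Omega$, and let
$\gamma_j\in\Aut(\Omega)$. If $\gamma_j(x_j)\to p$ for points $x_j$ in a
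compact subset of $\Omega$, then $\gamma_j\to p$ locally uniformly.
\end{lemma}

\begin{proof}
By Montel's theorem it suffices to consider a subsequence along which
$x_j\to x\in\Omega$ and $\gamma_j\to\gamma:\Omega\to\overline\Omega$. If
$\psi$ peaks at $p$, then $\psi\circ\gamma=\lim\psi\circ\gamma_j$ is
holomorphic, has modulus at most one, and equals one at $x$. Hence
$\psi\circ\gamma\equiv1$ and $\gamma\equiv p$.
\end{proof}

\begin{proposition}\label{prop:contract}
Let $\Omega$ be a bounded domain with $\Omega=\Aut(\Omega)\cdot K$ for a
compact set $K$. If $\partial\Omega$ is continuous near a peak point $p$,
then $\Omega$ is holomorphically contractible on compact sets.
\end{proposition}

\begin{proof}
Let $v$ be a short vector in the positive $x_{2n}$-direction of
\eqref{eq:graph}. Then $p+v\in\Omega$, and a sufficiently small Euclidean
ball $U_0$ about $p$ satisfies
\[
 (\Omega\cap U_0)+sv\subset\Omega\quad(0\le s\le1),
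 \qquad U_0+v\subset\Omega .
\]
Let $W\Subset\Omega$. Write a sequence of points of $\Omega$ tending to $p$
as $\gamma_j(x_j)$ with $x_j\in K$. By Lemma~\ref{lem:peak}, some
$\gamma=\gamma_j$ maps $W$ into $\Omega\cap U_0$. The maps
\[
 x\longmapsto\gamma^{-1}\bigl(\gamma(x)+sv\bigr),\qquad0\le s\le1,
\]
followed by the maps
\[
 x\longmapsto\gamma^{-1}\bigl((1-s)\gamma(x)+sp+v\bigr),\qquad0\le s\le1,
\]
form the required homotopy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The Harish-Chandra realization of a bounded symmetric domain is bounded and
convex, so (i) implies (ii) and (iv). Peak points exist, so (ii) implies
(iii). Contraction toward the star center shows that (iv) implies (v).

Assume (iii) or (v). Then $\Omega$ is holomorphically contractible on
compact sets, by Proposition~\ref{prop:contract} in the first case and by
restriction in the second. In particular, it is the universal cover of the
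compact manifold $M=\Omega/\Gamma$. This manifold is hyperbolic because
$\Omega$ is bounded. The Bergman kernel of $\Omega$ defines a Hermitian
metric on the canonical bundle of $M$ whose curvature is the Bergman metric,
so that bundle is ample. Theorem~\ref{thm:intrinsic} gives (i).
\end{proof}

\section{Domains with $C^1$ boundary}\label{sec:C1}

Every bounded homogeneous domain, and so every bounded symmetric domain, is
biholomorphic to a Siegel domain~\cite{VGP}
\begin{equation}\label{eq:siegel}
 S=\{(z,w)\in\C^k\times\C^{n-k}:\im z-Q(w,w)\in V\}.
\end{equation}
Here $1\le k\le n$, the set $V\subset\R^k$ is an open convex cone containing
no line, and $Q$ is a $\C^k$-valued Hermitian form with
$Q(w,w)\in\overline V\setminus\{0\}$ for $w\ne0$. Hermitian forms are linear
in the first variable. If $k=1$, then $S$ is biholomorphic to the ball. We
shall prove the following.

\begin{theorem}\label{thm:siegel}
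Let $F$ be a biholomorphism from the Siegel domain \eqref{eq:siegel} onto a
bounded domain $\Omega$ whose boundary is $C^1$ near a peak point. Then
$k=1$.
\end{theorem}

\subsection{Boundary profiles of translations}

In this subsection $S\subset\C^n$ may be any taut domain biholomorphic to a
bounded domain $\Omega$. A Siegel domain is taut, being convex and free of
complex lines. Taut domains are pseudoconvex, so $S$ has a complete metric
satisfying \eqref{eq:KE}, by Mok--Yau~\cite{MY}.

Fix a closed Euclidean ball $B\subset S$ with center $o$. For a vector field
or matrix function on $S$, let $\|\cdot\|_B$ be the maximum over $B$ of its
Euclidean or operator norm. For a vector field $Y$ and a unit vector $\nu$,
let $Y\otimes\nu^*$ be the matrix function $v\mapsto\ip v\nu Y$.

\begin{lemma}\label{lem:profile}
Let $G_j:S\to\Omega$ be biholomorphisms converging locally uniformly to a
point $q\in\partial\Omega$. Suppose that $\partial\Omega$ is $C^1$ near $q$,
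with inner unit normal $\nu$ at $q$. Put $\Lambda_j(\xi)=G_j'(\xi)^{-1}$.
Then, along a subsequence,
\[
 \Lambda_j/\|\Lambda_j\|_B\longrightarrow Y\otimes\nu^*
 \quad\text{locally uniformly on }S,
\]
where $Y$ is a semicomplete holomorphic vector field, $\|Y\|_B=1$, and $iY$
is complete.
\end{lemma}

We call such a field $Y$ a \emph{profile} of the sequence $(G_j)$.

\begin{proof}
Let $\Pi=\{v\in\C^n:\re\ip v\nu>0\}$. Since the boundary is $C^1$, for each
compact $L\subset\Pi$ there are $c_0>0$ and a neighborhood $U$ of $q$ with
\begin{equation}\label{eq:push}
 (\Omega\cap U)+cv\subset\Omega\qquad(v\in L,\ 0\le c\le c_0).
\end{equation}
Choose $\eta>0$ so small that the closed $\eta$-neighborhood $B'$ of $B$
lies in $S$, and that every holomorphic map $T$ with $\|T-\id\|_B\le\eta$
has $|\det T'(o)|\ge\frac12$.

For large $j$ and $0\le c\le c_0$, the map
$T_{j,c}=G_j^{-1}\circ(G_j+c\nu)$ is defined near $B$, and $T_{j,0}=\id$.
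For fixed $c>0$ we have $G_j(o)+c\nu\to q+c\nu$, whereas $G_j\to q$
uniformly on $B'$. Hence $T_{j,c}(o)\notin B'$ for large $j$. It follows
that there is a least $c_j>0$ with $\|T_{j,c_j}-\id\|_B=\eta$, and that
$c_j\to0$. Put
\[
 \varphi_j(v,\xi)=G_j^{-1}\bigl(G_j(\xi)+c_jv\bigr).
\]
By \eqref{eq:push}, these maps are eventually defined and holomorphic on
each relatively compact subdomain of $\Pi\times S$. Since
$\varphi_j(\nu,o)\in B'$, a subsequence converges to a holomorphic map
$\varphi:\Pi\times S\to S$. The functions $\det\partial_\xi\varphi_j$ have
no zeros and have modulus at least $\frac12$ at $(\nu,o)$. By Hurwitz's
theorem, $\partial_\xi\varphi$ is everywhere invertible.

Differentiating $G_j(\varphi_j(v,\xi))=G_j(\xi)+c_jv$ in $\xi$ and in $v$
gives
\[
 c_j\Lambda_j(\xi)
 =\partial_\xi\varphi_j(v,\xi)^{-1}\,\partial_v\varphi_j(v,\xi).
\]
Thus $c_j\Lambda_j$ converges locally uniformly on $S$ to a holomorphic
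matrix function $\Lambda$.

For $v\in\Pi$, the curve $s\mapsto\varphi_j(sv,\xi)$ is the integral curve
of $c_j\Lambda_jv$ starting at $\xi$. These fields are uniformly bounded
near $\xi$, so $|\varphi_j(sv,\xi)-\xi|\le Cs$ for small $s$. In the limit,
$s\mapsto\varphi(sv,\xi)$ is an integral curve of $\Lambda v$, defined for
all $s>0$ and tending to $\xi$ as $s\downarrow0$. Hence $\Lambda v$ is
semicomplete. Also $\Lambda\nu\ne0$, because
$\|\varphi(\nu,\cdot)-\id\|_B=\eta$.

Fix $\xi\in S$. By Lemma~\ref{lem:div}(ii), the complex linear functional
$v\mapsto\Div(\Lambda v)(\xi)$ has nonpositive real part on $\Pi$. It is
therefore a real multiple of $\ip v\nu$. If $\ip v\nu=0$, it follows that
$\Div(\Lambda v)\equiv0$, and so $\Lambda v=0$ by Lemma~\ref{lem:div}(i).
Thus $\Lambda=(\Lambda\nu)\otimes\nu^*$. Furthermore $\Div(\Lambda\nu)$ is
real, so $i\Lambda\nu$ is complete by Lemma~\ref{lem:div}(iii). Take
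$Y=\Lambda\nu/\|\Lambda\nu\|_B$.
\end{proof}

\subsection{Profiles along dilations}

Return to the Siegel domain \eqref{eq:siegel}, and fix $e\in V$. The maps
\begin{gather*}
 \sigma_t(z,w)=(tz,\sqrt t\,w),\\
 \tau_{a,c}(z,w)=\bigl(z+a+2iQ(w,c)+iQ(c,c),\ w+c\bigr),
\end{gather*}
with $t>0$ and $(a,c)\in\R^k\times\C^{n-k}$, are automorphisms of $S$. Write
$\sigma_t^*Y=(\sigma_t')^{-1}(Y\circ\sigma_t)$, and use the same formula for
matrix functions.

By Kaup--Matsushima--Ochiai~\cite{KMO}, the complete holomorphic vector
fields on $S$ form a finite-dimensional real vector space
\[
 \mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_{-1/2}\oplus\mathfrak g_0
 \oplus\mathfrak g_{1/2}\oplus\mathfrak g_1 .
\]
Here $\sigma_t^*$ acts on $\mathfrak g_\lambda$ as multiplication by
$t^\lambda$, and $\mathfrak g_{-1}$ consists of the constant fields $(b,0)$
with $b\in\R^k$. For $Y\in i\mathfrak g$ we write $Y=\sum Y_\lambda$ with
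$Y_\lambda\in i\mathfrak g_\lambda$.

\begin{lemma}\label{lem:dichotomy}
Let $G:S\to\Omega$ be biholomorphic. Suppose that $G_t=G\circ\sigma_t$
converges locally uniformly, as $t\downarrow0$, to a boundary point near
which $\partial\Omega$ is $C^1$. Put $\Lambda_t=(G_t')^{-1}$ and
$\mu(t)=\|\Lambda_t\|_B$. Then at least one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $t\mu(t)\to0$ as $t\downarrow0$;
\item every profile of every sequence $(G_{t_j})$ with $t_j\to0$ is a
constant field $(ib,0)$ with $b\in\overline V$ and $|b|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of all these profiles. It is a closed subset of
the unit sphere of $(i\mathfrak g,\|\cdot\|_B)$. We have
$\Lambda_{st}=\sigma_s^*\Lambda_t$. Hence, if
$\Lambda_{t_j}/\mu(t_j)\to Y\otimes\nu^*$ and $s_j\to s>0$, then
\begin{equation}\label{eq:zoom}
 \frac{\mu(s_jt_j)}{\mu(t_j)}\to\|\sigma_s^*Y\|_B,\qquad
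 \frac{\Lambda_{s_jt_j}}{\mu(s_jt_j)}\to Y^{(s)}\otimes\nu^*,
\end{equation}
where $Y^{(s)}=\sigma_s^*Y/\|\sigma_s^*Y\|_B$. In particular
$Y^{(s)}\in\mathcal P$.

Suppose first that $Y_{-1}=0$ for every $Y\in\mathcal P$. Then
$\|\sigma_s^*Y\|_B\le Cs^{-1/2}$ for $0<s\le1$, uniformly on $\mathcal P$.
Fix $s<1$ with $Cs^{-1/2}<s^{-3/4}$. By Lemma~\ref{lem:profile} and
\eqref{eq:zoom}, $\mu(st)\le s^{-3/4}\mu(t)$ for all small $t$. Since $\mu$
is continuous, iteration gives $\mu(t)=O(t^{-3/4})$, and (i) holds.

Suppose now that $Y_{-1}\ne0$ for some $Y\in\mathcal P$. For every such $Y$,
\begin{equation}\label{eq:attract}
 Y^{(s)}\longrightarrow Y_{-1}/\|Y_{-1}\|_B\qquad(s\downarrow0),
\end{equation}
and the convergence is uniform where $\|Y_{-1}\|_B\ge\frac12$. The limit
belongs to the compact set $\mathcal A=\mathcal P\cap i\mathfrak g_{-1}$,
which is therefore nonempty. An element $(ib,0)$ of $\mathcal A$ is
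semicomplete. Following its flow from $(ie,0)$ gives $e+sb\in V$ for all
$s>0$, so $b\in\overline V$. To prove (ii), it remains to show that
\[
 d(t)=\min_{X\in\mathcal A}
 \bigl\|\Lambda_t/\mu(t)-X\otimes\nu^*\bigr\|_B
\]
tends to zero. We already know that $\liminf_{t\downarrow0}d(t)=0$.

Let $\varepsilon>0$ be so small that $\|Y_{-1}\|_B\ge\frac12$ whenever
$Y\in\mathcal P$ is within distance $\varepsilon$ of $\mathcal A$. By
\eqref{eq:attract}, there is $s_0\in(0,1)$ such that $Y^{(s)}$ is within
$\varepsilon/2$ of $\mathcal A$ for all these $Y$ and all $s\le s_0$. For
all sufficiently small $t$, we then have
\begin{equation}\label{eq:trap}
 d(t)\le\varepsilon\quad\Longrightarrow\quad
 d(st)\le\varepsilon\ \text{ for all }s\in[s_0^2,s_0].
\end{equation}
Indeed, a sequence of counterexamples would give, by
Lemma~\ref{lem:profile} and \eqref{eq:zoom}, a profile $Y$ within
$\varepsilon$ of $\mathcal A$ and an $s\in[s_0^2,s_0]$ for which $Y^{(s)}$
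has distance at least $\varepsilon$ from $\mathcal A$.

Choose a small $t_1$ with $d(t_1)\le\varepsilon$. Every number in $(0,s_0]$
is a finite product of numbers in $[s_0^2,s_0]$. Thus \eqref{eq:trap} gives
$d(t)\le\varepsilon$ for all $t\le s_0t_1$. Hence $d(t)\to0$.
\end{proof}

\subsection{Boundary uniqueness on a half-plane}

We need three classical facts. The first is Fatou's theorem on $S$. If $f$
is bounded and holomorphic on $S$, there is
$f^*\in L^\infty(\R^k\times\C^{n-k})$ with $\|f^*\|_\infty=\sup|f|$ such
that, for almost every $(a,c)$,
\begin{equation}\label{eq:fatou}
 f\circ\tau_{a,c}\circ\sigma_t\longrightarrow f^*(a,c)
 \quad\text{locally uniformly as }t\downarrow0 .
\end{equation}
To obtain this form, recall that $f$ is the Poisson--Szeg\H{o} integral of
its boundary function on the Shilov boundary~\cite{Koranyi}, which is
identified with the group of the maps $\tau_{a,c}$. The kernel is a
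probability density, equivariant under these maps and under the dilations.
So \eqref{eq:fatou} holds pointwise at each Lebesgue point of $f^*$ on this
group with dilations, and then locally uniformly by Montel's theorem.

The other two facts concern a holomorphic function on the upper half-plane
$\mathbb H$, with no growth assumption; see~\cite[Chapter~6]{Pommerenke}.
By Plessner's theorem, at almost every $x\in\R$ either the function has a
finite nontangential limit, or its cluster set in every Stolz angle at $x$
is the whole Riemann sphere. By the Luzin--Privalov theorem, the function
vanishes identically if it has nontangential limit zero on a set of positive
measure.

\begin{proof}[Proof of Theorem~\ref{thm:siegel}]
Let $\psi$ peak at $p$, and let $U$ be an open neighborhood of $p$ in which
$\partial\Omega$ is $C^1$. Apply \eqref{eq:fatou} to the components of $F$
and to $\psi\circ F$. Since $F$ is proper, $F^*\in\partial\Omega$ almost
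everywhere. Moreover $\|\psi\circ F^*\|_\infty=1$, while $|\psi|$ is bounded
by a constant less than one on $\overline\Omega\setminus U$. Hence
$F^*\in U$ on a set of positive measure.

By Fubini's theorem, some line $\{(a+xe,c):x\in\R\}$ contains a set of
positive length on which \eqref{eq:fatou} holds for $F$ with limit in
$U\cap\partial\Omega$. Replace $F$ by $F\circ\tau_{a,c}$. We obtain a set
$E\subset\R$ of positive measure such that Lemma~\ref{lem:dichotomy} applies
to $G=F\circ\tau_{xe,0}$ for every $x\in E$.

For $\zeta\in\mathbb H$, let $Z(\zeta)$ be the $k\times n$ matrix formed by
the first $k$ rows of $F'(\zeta e,0)^{-1}$. It is holomorphic in $\zeta$ and
has rank $k$. Choose a real linear functional $\ell$ that is positive on
$\overline V\setminus\{0\}$, and extend it complex linearly to $\C^k$. Let
$f_l(\zeta)$ be the value of $\ell$ on the $l$th column of $Z(\zeta)$.
Removing a null set from $E$, we may assume that Plessner's alternative
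holds for $f_1,\ldots,f_n$ at every point of $E$.

We claim that every $2\times2$ minor of $Z$ has nontangential limit zero at
every $x\in E$. Fix $x$, and let $\Lambda_t$, $\mu$ and $\nu$ be the
corresponding objects. Since $G_t(z,w)=F(xe+tz,\sqrt t\,w)$,
\begin{equation}\label{eq:rows}
 \frac{Z(x+t\zeta)}{t\mu(t)}
 =\text{the first $k$ rows of }\frac{\Lambda_t(\zeta e,0)}{\mu(t)} .
\end{equation}
By Lemma~\ref{lem:profile}, as $t\downarrow0$ the right side stays bounded
and its $2\times2$ minors tend to zero, uniformly for $\zeta$ in compact
subsets of $\mathbb H$. The points $x+t\zeta$ with $\im\zeta=1$ and
$|\re\zeta|\le A$ sweep out an arbitrary Stolz angle. So the claim follows
once $t\mu(t)$ is known to be bounded as $t\downarrow0$.

This is clear in case (i) of Lemma~\ref{lem:dichotomy}. In case (ii), choose
$l$ with $\nu_l\ne0$. By \eqref{eq:rows}, every subsequential limit of the
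functions
\[
 \zeta\longmapsto\frac{f_l(x+t\zeta)}{t\mu(t)}
\]
is a constant $i\,\ell(b)\,\overline{\nu_l}$ with $b\in\overline V$ and
$|b|=1$. The numbers $\ell(b)$ have a positive lower bound. Hence $f_l/|f_l|$
has the nontangential limit $i\overline{\nu_l}/|\nu_l|$ at $x$, and
\[
 t\mu(t)\le C|f_l(x+it)|\qquad\text{for small }t .
\]
The first property excludes the second alternative in Plessner's theorem.
Thus $f_l$ has a finite nontangential limit at $x$, and $t\mu(t)$ is
bounded. This proves the claim.

By the Luzin--Privalov theorem, all $2\times2$ minors of $Z$ vanish
identically. Since $Z$ has rank $k$, we conclude that $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\Omega$ covers a compact manifold, it is symmetric by
Theorem~\ref{thm:A}. So in both cases $\Omega$ is homogeneous, and it is
biholomorphic to a Siegel domain \eqref{eq:siegel}.
Theorem~\ref{thm:siegel} gives $k=1$.
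\end{proof}

\section{Teichm\"uller spaces}\label{sec:teich}

Lemma~\ref{lem:profile} does not use a compact quotient. It needs only a
sequence of automorphisms converging to a $C^1$ boundary point.

\begin{proposition}\label{prop:quasiprojective}
Let $\Omega$ be a bounded taut domain that covers a quasi-projective
manifold. If $\partial\Omega$ is $C^1$ near a peak point, then
$\Aut(\Omega)$ contains a nontrivial one-parameter subgroup.
\end{proposition}

\begin{proof}
Let $\Omega/\Gamma$ be quasi-projective, let $\psi$ peak at the given point
$p$, and put
\[
 u(z)=\sup_{\gamma\in\Gamma}|\psi(\gamma(z))| .
\]
The functions $\psi\circ\gamma$ are locally equicontinuous. Hence $u$ is
continuous, bounded, plurisubharmonic and $\Gamma$-invariant. It descends to
$\Omega/\Gamma$ and extends plurisubharmonically to a smooth projective
compactification. It is therefore constant, with value $\sup|\psi|=1$.

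Fix $o\in\Omega$. There are $\gamma_j\in\Gamma$ with
$|\psi(\gamma_j(o))|\to1$, and thus $\gamma_j(o)\to p$. By
Lemma~\ref{lem:peak}, $\gamma_j\to p$ locally uniformly.
Lemma~\ref{lem:profile}, with $S=\Omega$ and $G_j=\gamma_j$, gives a nonzero
complete holomorphic vector field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Royden~\cite{Royden} proved that the Kobayashi metric of $\mathcal T_g$ is
the Teichm\"uller metric, and that every automorphism is induced by a
mapping class. Thus $\mathcal T_g$ is taut and $\Aut(\mathcal T_g)$ is
discrete. On the other hand, $\mathcal T_g$ covers the moduli space of
curves with a level-three structure, which is a quasi-projective manifold.
A realization as in the theorem would contradict
Proposition~\ref{prop:quasiprojective}.
\end{proof}

\section{Examples and limits of the hypotheses}\label{sec:examples}

\subsection{The regularity of the boundary}

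For $n\ge2$ the polydisc has Lipschitz boundary and covers a compact
manifold. So $C^1$ cannot be replaced by Lipschitz in Theorem~\ref{thm:B}.
The next example shows that some condition on the boundary is needed to
obtain symmetry.

\begin{proposition}
There is a contractible bounded domain $\Omega\subset\C^2$ that covers a
compact complex surface and is not holomorphically contractible. In no
bounded realization of $\Omega$ is the boundary continuous near any peak
point.
\end{proposition}

\begin{proof}
Kodaira~\cite{Kodaira} constructed compact surfaces $M$ that fiber smoothly
and holomorphically over a curve, with base and fibers of genus at least
two, and with $2c_2<c_1^2<3c_2$. By simultaneous uniformization, the
universal cover of $M$ is a contractible bounded domain
$\Omega\subset\C^2$; see Griffiths~\cite{Griffiths}. Compact quotients of
the bidisc satisfy $c_1^2=2c_2$, and those of the ball satisfy
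$c_1^2=3c_2$. Hence $\Omega$ is not symmetric, and Theorem~\ref{thm:A} gives
the remaining assertions.
\end{proof}

\subsection{The assumptions of the uniqueness theorem}

Neither hypothesis of Theorem~\ref{thm:unique} can be omitted. Realize the
ball as $\{\rho>0\}$, where $\rho=\im z-|w|^2$. Euclidean volume is a
constant times $\rho^{n+1}$ times invariant volume; this is the relation
exploited in~\cite{MZ}. The inward translation $Y=i\,\partial/\partial z$
therefore has
\[
 \Div Y=-\frac{n+1}{2\rho}<0 .
\]
Here the automorphism group is cocompact but not discrete.

In the other direction, there are small smooth perturbations of the ball in
$\C^n$, $n\ge2$, with no nontrivial automorphisms~\cite{BSW}. They are
convex and contain the origin. The field $-\sum z^j\partial_j$ is
semicomplete on them, so its divergence has nonpositive real part. Here the
group is discrete but not cocompact.

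\subsection{Quotients of finite volume}

Compactness of the quotient enters through the uniform constant $A$ in the
proof of Theorem~\ref{thm:unique}, and through Theorem~\ref{thm:split}. We
do not know whether Theorems~\ref{thm:A} and~\ref{thm:B} remain true for
quotients of finite volume. Proposition~\ref{prop:quasiprojective} is the
only result for general noncompact quotients obtained here.

\end{document}
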